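\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{block}[thm]{}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}

\begin{document}
\title{\bf Characteristic alternating quotients of surface groups and
components of Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the fundamental group of a closed orientable surface of any
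genus $g\geq 2$ has infinitely many characteristic quotients which are
alternating groups. We deduce that the stable classification of coverings with
monodromy group $A_n$, due to Livingston for unbranched coverings and to
Conway and Parker for coverings of the sphere, holds in no range independent
of $n$.
\end{abstract}

\section*{Introduction}
By a theorem of Livingston, the unbranched coverings of a closed oriented
surface with a given finite Galois group $Q$ are classified topologically by
an invariant in $H_2(Q,\mathbb{Z})$, provided the genus of the base is large
(\cite{Li}, see also \cite{DT} Section~6). For the alternating group $A_n$,
$n\geq 8$, this gives a least integer $g_0(n)$ such that every surface of
genus $g\geq g_0(n)$ has exactly two topological types of unbranched coverings
of degree $n$ with monodromy group $A_n$. The theorem of Conway and Parker is
the counterpart for branched coverings of $\mathbb{P}^1$ (see \cite{FV},
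\cite{RV}). It shows that there are at most two types with monodromy group
$A_n$ and local monodromies in a given conjugacy class, provided the number
of branch points is large. In both cases the types correspond to the
connected components of a Hurwitz space.

One may ask whether a single bound serves for all finite simple groups. This
is the analogue for surfaces of Wiegold's conjecture on free groups, and we
refer to \cite{Lu} for this circle of questions. The strongest possible
failure is a \emph{characteristic} simple quotient, that is, one whose kernel
is preserved by all automorphisms. Funar and Lochak constructed such quotients
of surface groups from quantum representations \cite{FL}. Their groups are of
Lie type. To our knowledge the question has remained open for the alternating
groups, which are, together with the symmetric groups, the monodromy groups of
almost all coverings of large degree.

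In this paper we settle it. Theorem~\ref{main} states that for every
$g\geq 2$ there are infinitely many $n$ such that $A_n$ is a characteristic
quotient of the surface group of genus $g$. In Theorem~\ref{unbranched} we
obtain, for every fixed $g\geq 2$ and infinitely many $n$, at least
$n^{1/(7g)}$ topological types of unbranched coverings with monodromy group
$A_n$, and we show that $g_0(n)>\frac{1}{23}\log n$ infinitely often.
Theorem~\ref{sphere} gives arbitrarily many types of coverings of
$\mathbb{P}^1$ with any fixed number $r\geq 4$ of branch points and with all
local monodromies in one conjugacy class. Another consequence is that the
fundamental groups of all oriented surface bundles with fiber of genus
$g\geq 3$ have infinitely many alternating quotients in common
(Corollary~\ref{bundles}).

The coverings come from the construction of Kodaira and Parshin (see
\cite{LV} Section~7). One considers the Galois coverings of the surface with
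group $\PSL_2(\Fp)$ and a single branch point, and lets the surface group act
on them by moving this point. The main step is Proposition~\ref{key}, which
implies that the mapping class group is doubly transitive on one explicit
orbit. We need neither a description of all orbits nor the classification of
finite simple groups.

We mention the earlier work closest to our method. Gilman proved that the
automorphism group of a free group of rank at least $3$ acts on its
$\PSL_2(\Fp)$-quotients as an alternating or symmetric group \cite{Gi}.
Similar results are due to Dunfield and Thurston for a fixed simple group and
large genus \cite{DT}, to Roberts and Venkatesh for many branch points
\cite{RV}, and to Meiri and Puder for Markoff triples \cite{MP}. We use two
devices from this literature: sliding a handle with trivial monodromy, as in
\cite{Li} and \cite{DT}, and raising a Dehn twist to a power which moves few
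points, as in \cite{MP}. For the free group of rank $2$, characteristic simple
quotients of Lie type were found by Chen, Lubotzky and Tiep \cite{CLT}, and
alternating ones by Hanany \cite{Ha}, who uses the action of the braid group
on quadruples of elements of $\PSL_2(\Fp)$. Our results do not bear on
Wiegold's conjecture for free groups of rank at least $3$, and we do not know
whether $g_0(n)$ tends to infinity along all integers $n$.

\section{Mapping class groups and coverings}

In \S\ref{notation}--\S\ref{generators} we fix the notation and recall some
properties of mapping class groups, for which we refer to \cite{FM}.

\begin{block}\label{notation}
Let $\Sigma$ be a closed oriented surface of genus $g\geq 2$, let
$x\in\Sigma$ and let $\pi=\pi_1(\Sigma,x)$. Let $\Gamma^{\pm}$ be the group of
isotopy classes of homeomorphisms of $(\Sigma,x)$ and let $\Gamma$ be its
orientation preserving subgroup. By the Dehn--Nielsen--Baer theorem
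$\Gamma^{\pm}=\Aut(\pi)$. We identify $\pi$ with the normal subgroup of inner
automorphisms. It consists of the mapping classes obtained by pushing $x$
along loops.

The group $F=\pi_1(\Sigma-x)$ is free on standard generators
$a_1,b_1,\ldots,a_g,b_g$, and $c=\prod[a_i,b_i]$ is a loop around $x$. We
write
\[
a=a_1,\quad b=b_1,\quad u=a_2,\quad v=b_2,\qquad
R=\langle a,b,a_3,b_3,\ldots,a_g,b_g\rangle ,
\]
and we use the same letter for a generator and the corresponding simple
closed curve. The group $\Gamma^{\pm}$ is also the group of those outer
automorphisms of $F$ which send $c$ to a conjugate of $c^{\pm1}$.

Throughout the paper $p\geq 53$ is a prime and $G=\PSL_2(\Fp)$. This group is
simple and $\Aut(G)=\PGL_2(\Fp)$. The order of an element of $G$ either equals
$p$ or divides $p^2-1$. The elements of order $p$ are the nontrivial elements
of trace $\pm2$, and each of them generates its own centralizer.
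\end{block}

\begin{dfn}
We denote by $\X$ the finite set of epimorphisms $F\to G$ modulo $\Aut(G)$,
equivalently the set of their kernels. The group $\Gamma^{\pm}$ acts on $\X$
by $f\rho=\rho\circ f_*^{-1}$. We use the same letter for an epimorphism and
its class. If $\alpha$ is a closed curve in $\Sigma-x$, then $o_\rho(\alpha)$
denotes the order of $\rho(\alpha)$.
\end{dfn}

\begin{block}\label{twists}
Let $T_\alpha$ be the Dehn twist about a simple closed curve
$\alpha\subset\Sigma-x$. It inserts a copy of $\alpha^{\pm1}$ into a loop at
every crossing with $\alpha$. Hence $T_\alpha^k\rho=\rho$ whenever
$o_\rho(\alpha)$ divides $k$. Put $U_\alpha=T_\alpha^m$, where $m=(p^2-1)^2$.
Since $m\equiv 1\pmod p$ we have
\begin{equation}\label{cond}
U_\alpha\rho=
\begin{cases}
T_\alpha\rho&\text{if }o_\rho(\alpha)\in\{1,p\},\\
\rho&\text{if }o_\rho(\alpha)\neq p.
\end{cases}
\end{equation}
The twist $T_{a_i}$ sends $b_i$ to $b_ia_i^{\pm1}$ and $T_{b_i}$ sends $a_i$
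to $a_ib_i^{\mp1}$. Each of them fixes the remaining generators. The signs
will play no role. The braid relation $T_aT_bT_a=T_bT_aT_b$ implies that $T_a$
commutes with $T_bT_a^2T_b$.

On the symplectic space $H=H_1(\Sigma,\Fp)$ the twist about a curve of class
$z$ acts as the transvection $\tau_z(\xi)=\xi+(\xi\cdot z)z$. If
$z\cdot z'\neq0$ and $\Pi$ is the plane spanned by $z$ and $z'$, then $\tau_z$
and $\tau_{z'}$ generate $\SL(\Pi)$, acting trivially on $\Pi^{\perp}$.
\end{block}

\begin{block}\label{generators}
Let $\Sigma'\subset\Sigma-x$ be the subsurface of genus $g-1$ which carries
the generators $u,v,a_3,b_3,\ldots,a_g,b_g$. The group $\Gamma$ is generated
by the twists about the $2g+1$ Humphries curves (\cite{Wa}, \cite{FM}
Section~4.4). In the standard position these are $a$, $b$, a curve $\gamma$
such that $a,u,\gamma$ bound a pair of pants in $\Sigma-x$, and $2g-2$ curves
contained in $\Sigma'$. If $g\geq 3$ the group $\Gamma$ is perfect (see
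\cite{Ko} Section~5).
\end{block}

The next lemma describes the usual handle slides (cf.\ \cite{DT} Section~6).

\begin{lem}\label{slide}
For every $w,w'\in R$ there is an element $S_{w,w'}\in\Gamma$ with the
following property. If $\rho(u)=1$, then $S_{w,w'}\rho$ is the class of the
epimorphism which agrees with $\rho$ on $R$ and on $u$, and sends $v$ to
$\rho(w)\rho(v)\rho(w')$. On the classes with $\rho(u)=1$ the element
$T_\gamma T_a^{-1}$ acts as one of the $S_{w,w'}$.
\end{lem}
\begin{proof}
Cut $\Sigma-x$ along $u$ and close the two holes with discs. The fundamental
group of the resulting surface $S$ is $R$. The space obtained from $\Sigma-x$
by attaching a disc along $u$ is homotopy equivalent to the union of $S$ and
an arc joining the centers of the two discs. Its fundamental group is
$F/\langle\!\langle u\rangle\!\rangle=R*\langle v\rangle$, where $v$ runs once
through the arc. Pushing one of the discs along a loop in $S$ gives a
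homeomorphism of $S$ which we may assume to be the identity on both discs. It
therefore defines an element of $\Gamma$. The induced automorphism of
$R*\langle v\rangle$ is the identity on $R$, and it multiplies $v$ by the
class of the loop or its inverse, on the left for one disc and on the right
for the other. This proves the first statement.

In $S$ the curves $a$ and $\gamma$ bound an annulus which contains exactly one
of the discs. Pushing this disc once around the annulus in the appropriate
direction gives $T_\gamma T_a^{-1}$, up to a power of $T_u$. The twist $T_u$
fixes every class with $\rho(u)=1$.
\end{proof}

\begin{lem}\label{trace}
Let $M,N\in G$. If $M$, $N$, $MN$ and $MN^{-1}$ all have order $p$, then $M$
and $N$ commute. If $M$ and $N$ have order $p$ and do not commute, then
$MN^k$ has order $p$ for at most two values of $k$ modulo $p$.
\end{lem}
\begin{proof}
Lift $M$ and $N$ to matrices of trace $2$ and choose a basis in which
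$N=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Then
$\tr(MN^k)=2+ks$, where $s$ is the lower left entry of $M$. If $s=0$, then $M$
is upper unitriangular and commutes with $N$. If $s\neq0$, then $2+ks=\pm2$
only for $k=0$ and $k=-4/s$. Both statements follow.
\end{proof}

\begin{block}\label{Y}
Let $\ell$ be one of the generators $a,b$. Let $Y\subset\Sigma-x$ be a regular
neighborhood of the union of the based loops $\ell,u,v$. It is a torus with
two holes, $\pi_1(Y)=\langle\ell,u,v\rangle$, and its complement is connected.
The space $V=H_1(Y,\Fp)$ is a three-dimensional subspace of $H$. The radical
$V_0$ of the intersection form on $V$ is spanned by the class of $\ell$. Let
$\Gamma_Y\subset\Gamma$ be the subgroup of mapping classes supported in $Y$.
It contains $T_\ell$.
\end{block}

\begin{lem}\label{homological}
Suppose $f\in\Gamma_Y$ acts trivially on $H$, and $\rho(\pi_1(Y))$ has order
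$p$. Then $f\rho=\rho$.
\end{lem}
\begin{proof}
Let $Z$ be the closure in $\Sigma-x$ of the complement of $Y$, and take the
base point on $\partial Y$. The group $F$ is generated by $\pi_1(Y)$,
$\pi_1(Z)$ and a loop $\delta_1\delta_2$, where $\delta_1\subset Y$ and
$\delta_2\subset Z$ are arcs joining the two components of $\partial Y$. For
each of these generators $\delta$ the element $f_*(\delta)\delta^{-1}$ lies in
$\pi_1(Y)$. Its class vanishes in $H$, hence in $V$. The restriction of $\rho$
to $\pi_1(Y)$ factors through $V$, so $\rho(f_*(\delta))=\rho(\delta)$.
\end{proof}

\begin{lem}\label{span}
Let $\eta\in\X$ and suppose that $\eta(\pi_1(Y))$ does not have order $p$.
Then $V$ is spanned by the classes of the simple closed curves
$\alpha\subset Y$ with $o_\eta(\alpha)\neq p$.
\end{lem}
\begin{proof}
The surface $Y$ is a regular neighborhood of a chain $\alpha_1,\beta,\alpha_2$
of simple closed curves, in which $\alpha_1$ and $\alpha_2$ are disjoint and
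each meets $\beta$ once. We orient them so that the class $\alpha_2-\alpha_1$
spans $V_0$.

Let $\Lambda$ be the image of $\Gamma_Y$ in $\Sp(H)$. It is transitive on
$V-V_0$. Indeed, by means of $\tau_{\alpha_1}$ and $\tau_\beta$ every vector
of $V-V_0$ can be moved into $\beta+V_0$, and
$\tau_{\alpha_2}\tau_{\alpha_1}^{-1}$ acts on $\beta+V_0$ as a nonzero
translation.

Suppose the classes in the statement span a proper subspace $W\subset V$. For
a fixed $z\in V-V_0$, the proportion of elements of $\Lambda$ which send $z$
into $W$ equals
\[
\frac{|W-V_0|}{|V-V_0|}\leq\frac{p^2-1}{p^3-p}=\frac1p .
\]
The seven classes $\beta$, $\alpha_i$, $\alpha_i\pm\beta$ $(i=1,2)$ lie in
$V-V_0$, and $p>7$. Replacing the chain by its image under a suitable element
of $\Gamma_Y$, we may therefore assume that none of them lies in $W$. They are
the classes of the simple closed curves $\beta$, $\alpha_i$,
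$T_\beta^{\pm1}(\alpha_i)$, so $o_\eta$ takes the value $p$ on all seven
curves.

Take the base point on $\beta$ and join it to $\alpha_i$ along $\beta$. Then
$\alpha_1,\beta,\alpha_2$ generate $\pi_1(Y)$, and the curves
$T_\beta^{\pm1}(\alpha_i)$ are freely homotopic to the two loops
$\alpha_i\beta^{\pm1}$. By Lemma~\ref{trace} both $\eta(\alpha_i)$ commute
with $\eta(\beta)$, so they are powers of $\eta(\beta)$. Hence
$\eta(\pi_1(Y))$ has order $p$, contrary to the hypothesis.
\end{proof}

\begin{block}\label{bochert}
We need two classical facts on permutation groups.

(i)\quad If exactly $d$ points are moved by both of two permutations, then
their commutator moves at most $3d$ points (see \cite{DM} Section~1.6).

(ii)\quad (Bochert, see \cite{DM} Theorem~5.4A.) Let a doubly transitive group
of degree $n>216$ contain a nontrivial element which moves fewer than $n/4$
points. Then it contains the alternating group.
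\end{block}

\begin{dfn}
Two coverings of oriented surfaces, possibly branched, have the same
\emph{topological type} if they are identified by orientation preserving
homeomorphisms of the total spaces and of the bases.
\end{dfn}

The topological types with given degree, monodromy group and branching
correspond to the connected components of the Hurwitz space in which the base
curve and the branch points are allowed to vary.

\begin{block}\label{galois}
The following facts are used only for counting components, in
Lemma~\ref{conjugates} and after it. Let $\M_{g,k}$ be the moduli stack over
$\mathbb{Q}$ of smooth curves of genus $g$ with $k$ marked points. Its
geometric fundamental group is the profinite completion of the pure mapping
class group \cite{Od}. Forgetting a point gives an exact sequence
(\cite{SGA} Exp.~XIII)
\[
1\to\widehat F\to\pi_1(\M_{g,2})\to\pi_1(\M_{g,1})\to1 .
\]
Thus the action of $\Gamma$ on $\X$ extends to the arithmetic fundamental
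group $\pi_1(\M_{g,1})$, and it defines a finite \'etale covering
$\mathcal{H}\to\M_{g,1}$ over $\mathbb{Q}$. The fiber over a complex pointed
curve $(X,x)$ is the set of isomorphism classes of connected Galois coverings
of $X$ which are unramified outside $x$ and have group isomorphic to $G$. The
components of $\mathcal{H}_{\mathbb{C}}$ correspond to the $\Gamma$-orbits
$\mathcal{O}\subset\X$. Every $\sigma\in\Aut(\mathbb{C})$ permutes the
components, and we write $\sigma\mathcal{O}$ for the conjugate orbit.

(i)\quad Two orbits are isomorphic $\Gamma$-sets if and only if the
corresponding components are isomorphic over $\M_{g,1}\otimes\mathbb{C}$. This
relation is therefore preserved by $\sigma$.

(ii)\quad A complex curve $X$ of genus $g$ is a fiber of
$\M_{g,1}\to\M_{g,0}$. Restricting to it the component which corresponds to
$\mathcal{O}$, one obtains an unbranched covering $X_{\mathcal{O}}\to X$ whose
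monodromy is the action of $\pi\subset\Gamma$ on $\mathcal{O}$. One has
$(X_{\mathcal{O}})^\sigma=(X^\sigma)_{\sigma\mathcal{O}}$. We recall that
conjugating a covering of curves by $\sigma$ preserves its degree, its
monodromy group and its ramification indices.

(iii)\quad The $\Aut(G)$-class of $\rho(c)$ is constant on each orbit
$\mathcal{O}$. By the branch cycle argument (\cite{Fr}, \cite{Vo} Lemma~2.8)
the class attached to $\sigma\mathcal{O}$ is its power with exponent
$\chi(\sigma)^{-1}$, where
$\chi:\Aut(\mathbb{C})\to\widehat{\mathbb{Z}}^{\times}$ is the cyclotomic
character. This character is surjective.
\end{block}

\section{Alternating quotients and Hurwitz spaces}

\begin{block}\label{base}
Let $\varphi$ denote Euler's function. There are $\varphi(p-1)>12$ generators
$\lambda$ of $\Fp^{\times}$, and $\lambda\mapsto\lambda-\lambda^{-1}$ takes
every value at most twice. We may thus choose a generator such that the
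nonzero element $t=\lambda-\lambda^{-1}$ satisfies
\begin{equation}\label{t}
kt\neq\pm4\qquad\text{for }k=1,2,3 .
\end{equation}
Define $\rho_0:F\to G$ by
\[
\rho_0(a)=A=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\rho_0(b)=B=\begin{pmatrix}1&0\\t&1\end{pmatrix},
\]
and $\rho_0(a_i)=\rho_0(b_i)=1$ for $i\geq2$. It is an epimorphism. We put
\[
O=\Gamma\rho_0\subset\X,\qquad n=|O| .
\]
The matrices $BA^{\pm k}$ and $AB^{\pm k}$ have trace $2\pm kt$. By \eqref{t}
we obtain, for $k=1,2,3$,
\begin{equation}\label{orders}
o_{T_a^k\rho_0}(a)=p,\quad o_{T_a^k\rho_0}(b)\neq p,\qquad
o_{T_b^k\rho_0}(a)\neq p,\quad o_{T_b^k\rho_0}(b)=p .
\end{equation}
In particular $T_a\rho_0\neq\rho_0$ and $T_b\rho_0\neq\rho_0$. Finally
$\tr[A,B]=2+t^2=\lambda^2+\lambda^{-2}$. The ratio of the eigenvalues of
$\rho_0(c)$ is therefore $\lambda^{\pm4}$, and $\rho_0(c)$ has order
\[
e=\frac{p-1}{\gcd(4,p-1)}\geq 13 .
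\]
\end{block}

\begin{pro}\label{key}
Let $\ell\in\{a,b\}$ and let $\rho_1=T_\ell\rho_0$. For every $\eta\in\X$
different from $\rho_0$ and $\rho_1$ there is an element $f\in\Gamma$ such
that $f\eta=\eta$ and $f\rho_0=\rho_1$.
\end{pro}
\begin{proof}
We use the notation of \S\ref{Y}. Let us call $\eta$ \emph{good} if such an
$f$ exists. Let $K\subset\Gamma$ be the subgroup which fixes both $\rho_0$ and
$\rho_1$. If $h\in K$ and $h\eta$ is good, then conjugation by $h$ shows that
$\eta$ is good. So we are free to replace $\eta$ by any point of $K\eta$.

\smallskip
Step 1.\; If $o_\eta(\ell)\neq p$, then by \eqref{cond} we may take
$f=U_\ell$.

\smallskip
Step 2.\; We claim that $\eta$ is good if $\eta(\pi_1(Y))$ does not have order
$p$. Let $\Omega\subset\Sp(H)$ be the image of the stabilizer of $\eta$ in
$\Gamma_Y$. If $\alpha\subset Y$ is a simple closed curve with
$o_\eta(\alpha)\neq p$, then $U_\alpha$ fixes $\eta$ and acts on $H$ as
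$\tau_\alpha$. By Lemma~\ref{span} the vectors $z\in V$ with $\tau_z\in\Omega$
span $V$. Two of them have nonzero intersection number. Let $\Pi$ be the plane
they span. Then $\SL(\Pi)\subset\Omega$, $V=\Pi\oplus V_0$ and
$V_0\subset\Pi^{\perp}$.

A third of these vectors has the form $z+s\ell$ with $z\in\Pi$ and
$s\in\Fp^{\times}$. Conjugating its transvection by $-1\in\SL(\Pi)$ we see
that $\tau_{-z+s\ell}\in\Omega$. Since $z\cdot\ell=0$ we have
\[
\tau_{z+s\ell}\,\tau_{-z+s\ell}=\tau_z^{2}\,\tau_\ell^{2s^2}.
\]
Here $\tau_z\in\SL(\Pi)$ and $2s^2\neq0$, so $\tau_\ell\in\Omega$. Thus there
is an $f\in\Gamma_Y$ which fixes $\eta$ and such that $T_\ell^{-1}f$ acts
trivially on $H$. The group $\rho_0(\pi_1(Y))$ is generated by $\rho_0(\ell)$
and has order $p$. Lemma~\ref{homological} gives
$f\rho_0=T_\ell\rho_0=\rho_1$, which proves the claim.

\smallskip
Step 3.\; It remains to consider the case where $P=\eta(\pi_1(Y))$ has order
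$p$ and is generated by $\eta(\ell)$. Both $\rho_0$ and $\rho_1$ send $u$ and
$v$ to $1$, so $T_u,T_v\in K$. These twists act on the pair
$(\eta(u),\eta(v))\in P^2$ by elementary transformations and do not change the
other values of $\eta$. We may therefore assume that $\eta(u)=1$. Since
$\eta(v)\in P\subset\eta(R)$, we have $\eta(R)=G$. We shall find in $K$ a
slide $S_{w,w'}$ which moves $\eta(v)$ out of $P$. It leaves $\eta(\ell)$
unchanged, so Step~2 will apply to $S_{w,w'}\eta$.

Suppose $\eta(v)\neq1$. Choose $w\in R$ such that $\eta(w)$ does not normalize
$P$. By Lemma~\ref{slide} the slide $S_{w,w^{-1}}$ belongs to $K$, and it
replaces $\eta(v)$ by $\eta(w)\eta(v)\eta(w)^{-1}\notin P$.

Suppose $\eta(v)=1$. Let $N_\eta,N_0,N_1$ be the kernels of the restrictions
of $\eta,\rho_0,\rho_1$ to $R$. All three epimorphisms send $u$ and $v$ to
$1$, and $\eta\neq\rho_0,\rho_1$ in $\X$. Hence $N_\eta\neq N_0,N_1$. These
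subgroups have the same index, so $\eta(N_0)$ and $\eta(N_1)$ are nontrivial
normal subgroups of $G$. Therefore
\[
\eta(N_0\cap N_1)\supset[\eta(N_0),\eta(N_1)]=[G,G]=G .
\]
Choose $w\in N_0\cap N_1$ with $\eta(w)\notin P$. The slide $S_{w,1}$ belongs
to $K$ and replaces $\eta(v)$ by $\eta(w)$. This completes the proof.
\end{proof}

\begin{pro}\label{two}
The group $\Gamma$ is doubly transitive on $O$, and
$|G|\leq n\leq|G|^{2g}$.
\end{pro}
\begin{proof}
Consider the graph with vertex set $O$ whose edges are the $\Gamma$-translates
of $\{\rho_0,T_a\rho_0\}$ and of $\{\rho_0,T_b\rho_0\}$.

CLAIM. \emph{This graph is connected.}

Let $C$ be the component of $\rho_0$. An element of $\Gamma$ which sends one
point of $C$ into $C$ preserves $C$. This applies to $T_a$ and $T_b$. It also
applies to the twists about curves in $\Sigma'$, since they fix $\rho_0$. By
\S\ref{generators} it remains to prove that $T_\gamma\rho_0\in C$.

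Let $\rho_1=T_a\rho_0$. For $M\in G$ let $\rho_{1,M}$ be the epimorphism which
agrees with $\rho_1$ on $R$ and on $u$, and sends $v$ to $M$. Let $N_0$ be the
kernel of $\rho_0|_R$. As in Step~3 above, $\rho_1\neq\rho_0$ implies
$\rho_1(N_0)=G$. If $w\in N_0$, then $S_{w,1}$ fixes $\rho_0$, so it preserves
$C$, and it sends $\rho_1\in C$ to $\rho_{1,\rho_1(w)}$. Hence
$\rho_{1,M}\in C$ for every $M\in G$. By Lemma~\ref{slide} the point
$T_\gamma\rho_0=(T_\gamma T_a^{-1})\rho_1$ is one of these. The claim follows.

Since $\rho_1(R)=G$, the classes $\rho_{1,M}$ are pairwise distinct. This
gives $n\geq|G|$. The upper bound is clear.

Removing a leaf of a spanning tree leaves a finite connected graph connected.
Our graph is vertex transitive, so it remains connected after the removal of
any vertex $\eta$. By Proposition~\ref{key} and its $\Gamma$-translates, the
two ends of an edge not containing $\eta$ lie in one orbit of the stabilizer
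of $\eta$. This stabilizer is therefore transitive on $O-\{\eta\}$.
\end{proof}

\begin{pro}\label{alt}
The image of $\Gamma$ in $\Sym(O)$ contains $\Alt(O)$.
\end{pro}
\begin{proof}
We apply Bochert's theorem to the element
\begin{equation}\label{E}
E=[U_a,\,U_bU_a^2U_b]=[U_a,U_b]\cdot(U_bU_a^2)[U_a,U_b](U_bU_a^2)^{-1},
\end{equation}
where $[f,h]=fhf^{-1}h^{-1}$. It acts nontrivially on $O$. Indeed,
\eqref{cond} and \eqref{orders} give
\[
(U_bU_a^2U_b)U_a\,\rho_0=T_a^3\rho_0,\qquad
U_a(U_bU_a^2U_b)\,\rho_0=T_b^2\rho_0,
\]
and these two points are different by \eqref{orders}.

Let $O_1\subset O$ consist of those $\rho$ for which
$\rho(\langle a,b\rangle)$ has order $1$ or $p$, and let $O_2=O-O_1$. Both
sets are invariant under $T_a$ and $T_b$. On $O_1$ we have $U_a=T_a$ and
$U_b=T_b$. Since $T_a$ commutes with $T_bT_a^2T_b$, the element $E$ acts
trivially on $O_1$.

A point of $O_2$ which is moved by both $U_a$ and $U_b$ belongs to
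\[
D=\{\rho\in O_2\mid o_\rho(a)=o_\rho(b)=p\}.
\]
Let $\rho\in D$. Then $\rho(a)$ and $\rho(b)$ do not commute. By
Lemma~\ref{trace}, $T_a^k\rho$ lies in $D$ for at most two values of $k$
modulo $p$. Hence the orbit of $\rho$ under $T_a$ has exactly $p$ points, at
most two of which lie in $D$. It follows that $|D|\leq2n/p$. By
\S\ref{bochert}(i) the commutator $[U_a,U_b]$ moves at most $6n/p$ points of
$O_2$. By \eqref{E} the element $E$ moves at most $12n/p<n/4$ points of $O$.
As $n\geq|G|>216$, Proposition~\ref{two} and \S\ref{bochert}(ii) give the
result.
\end{proof}

\begin{thm}\label{main}
Let $\pi$ be the fundamental group of a closed orientable surface of genus
$g\geq2$. For every prime $p\geq53$ there is a subgroup $N\subset\pi$,
invariant under all automorphisms of $\pi$, such that
\[
\pi/N\cong A_n,\qquad|\PSL_2(\Fp)|\leq n\leq|\PSL_2(\Fp)|^{2g}.
\]
In particular, infinitely many alternating groups are characteristic quotients
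of $\pi$.
\end{thm}
\begin{proof}
Let $N$ be the kernel of the action of $\pi\subset\Gamma$ on $O$.

We first show that $N\neq\pi$. Let $u'$ be a simple closed curve which
together with $u$ bounds an annulus containing $x$. Pushing $x$ once, in the
appropriate direction, along a curve which meets $u$ once, we obtain an
element $h\in\pi$ which carries $u$ to $u'$. Since $\rho_0(u)=1$, the element
$\rho_0(u')$ is conjugate to $\rho_0(c)^{\pm1}$. Thus $o_{\rho_0}(u')=e$,
while $o_{h\rho_0}(u')=o_{\rho_0}(u)=1$. So $h\rho_0\neq\rho_0$.

The image of $\pi$ in $\Sym(O)$ is thus a nontrivial normal subgroup of the
image of $\Gamma$. By Proposition~\ref{alt} it contains $\Alt(O)$. The sign of
the action of $\pi$ is a $\Gamma$-invariant element of
$H^1(\Sigma,\mathbb{F}_2)$. It vanishes, because $\Gamma$ acts on this space
as the full symplectic group. Therefore $\pi/N\cong\Alt(O)$.

It remains to prove that $O$ is invariant under $\Gamma^{\pm}$, for then $N$
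is normal in $\Gamma^{\pm}=\Aut(\pi)$. Consider the involution of $F$ which
exchanges $a$ with $b$, and $a_i$ with $b_{g+2-i}$ for $2\leq i\leq g$. It
sends $c$ to a conjugate of $c^{-1}$, so it defines an element of
$\Gamma^{\pm}-\Gamma$. Its effect on $\rho_0$ is to exchange $A$ and $B$.
Conjugation by
$\left(\begin{smallmatrix}0&1\\t&0\end{smallmatrix}\right)\in\PGL_2(\Fp)$ has
the same effect. Hence this element fixes the class $\rho_0$ and preserves
$O$.
\end{proof}

\begin{cor}\label{bundles}
Let $g\geq3$ and let $n$ be one of the integers of Theorem~\ref{main}. The
fundamental group of every oriented $\Sigma$-bundle over a connected CW
complex maps onto $A_n$, in such a way that the group of the fiber already
maps onto $A_n$. This applies in particular to all closed oriented
$3$-manifolds which fiber over the circle with fiber $\Sigma$.
\end{cor}
\begin{proof}
Since $\pi$ has trivial center, it is a normal subgroup of the fundamental
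group of the total space. Conjugation maps the latter group to $\Gamma$,
extending the inclusion of $\pi$. The group $\Gamma$ is perfect, so its image
in $\Sym(O)$ is $\Alt(O)$.
\end{proof}

To obtain many coverings of one and the same degree we pass to the Galois
conjugates of $O$, in the sense of \S\ref{galois}.

\begin{lem}\label{conjugates}
The orbit $O$ has at least $\varphi(e)/2$ distinct conjugates $\sigma O$. Each
of them has $n$ points, and $\pi$ acts on it as the alternating group. The
kernels of the actions of $\pi$ on distinct conjugates are distinct.
\end{lem}
\begin{proof}
The ratio of the eigenvalues of $\rho_0(c)^k$ is $\lambda^{\pm4k}$. So
$\rho_0(c)^k$ and $\rho_0(c)^l$ are conjugate under $\Aut(G)$ only if
$k\equiv\pm l\pmod e$. The first statement now follows from
\S\ref{galois}(iii). The second follows from \S\ref{galois}(ii) and the proof
of Theorem~\ref{main}.

Suppose the actions of $\pi$ on $\sigma O$ and $\sigma'O$ have the same
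kernel. Since $\Aut(A_n)=S_n$, there is a $\pi$-equivariant bijection
$\sigma O\to\sigma'O$. The centralizer of $A_n$ in $S_n$ is trivial, so the
permutation induced by an element of $\Gamma$ is determined by the action of
this element on $\pi$ by conjugation. The bijection is therefore
$\Gamma$-equivariant. By \S\ref{galois}(i) the orbits $O$ and
$O'=\sigma^{-1}\sigma'O$ are isomorphic $\Gamma$-sets. Hence some $\eta\in O'$
has the same stabilizer as $\rho_0$. If $O'\neq O$, then Proposition~\ref{key}
gives an element which fixes $\eta$ and moves $\rho_0$, a contradiction. Thus
$\sigma O=\sigma'O$.
\end{proof}

\begin{thm}\label{unbranched}
\renewcommand{\theenumi}{\roman{enumi}}
\begin{enumerate}
\item Let $g\geq2$. For infinitely many $n$, the closed oriented surface of
genus $g$ has at least $n^{1/(7g)}$ topological types of unbranched coverings
of degree $n$ with monodromy group $A_n$. Each of these types consists of a
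single isomorphism class of coverings of the given surface.
\item One has $g_0(n)>\frac1{23}\log n$ for infinitely many $n$.
\end{enumerate}
\end{thm}
\begin{proof}
Consider the coverings of $\Sigma$ defined by the actions of $\pi$ on the
conjugates of $O$. Each of these actions extends to $\Gamma$, so the
isomorphism class of the covering is fixed by every orientation preserving
homeomorphism of $\Sigma$. By Lemma~\ref{conjugates} the coverings are
pairwise non-isomorphic. They therefore give at least $\varphi(e)/2$
topological types. Since $e\geq(p-1)/4$, we have $\varphi(e)/2\geq p^{6/7}$
for all large $p$. Moreover $|G|\leq n\leq|G|^{2g}<p^{6g}$. This proves~(i).

For (ii) take $p=53$. Then $e=13$ and $|G|=74412$. For every $g\geq2$ we
obtain an integer $n_g\leq74412^{2g}$ for which there are at least six types
in genus $g$. Hence
\[
g_0(n_g)>g\geq\frac{\log n_g}{2\log74412}>\frac{\log n_g}{23}.
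\]
The first inequality also shows that $n_g$ takes infinitely many values.
\end{proof}

We now transfer the result to coverings of the sphere.

\begin{thm}\label{sphere}
Let $r\geq4$ and let $g=(r-1)(r-2)/2$. For infinitely many $n$ there is a
nontrivial conjugacy class of $A_n$ with the following property. The Hurwitz
space of coverings of $\mathbb{P}^1$ of degree $n$, with monodromy group $A_n$
and with $r$ branch points whose local monodromies lie in this class, has at
least $n^{1/(7g)}$ connected components. Each of these components has degree
one over the space of branch loci.
\end{thm}
\begin{proof}
Fix a set $\mathcal{B}=\{z_1,\ldots,z_r\}$ of $r$ rational numbers. Let $X$ be
the smooth projective curve $w^r=\prod(z-z_i)$. It is defined over
$\mathbb{Q}$, it has genus $g\geq3$, and it is a cyclic covering of
$\mathbb{P}^1$ with branch locus $\mathcal{B}$. We identify $X$ with $\Sigma$.
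Let $\Delta$ be the quotient of $\pi_1(\mathbb{P}^1-\mathcal{B})$ by the
$r$-th powers of the loops around the $z_i$. Then $\pi$ is the kernel of the
homomorphism $\Delta\to\mathbb{Z}/r$ which sends each of these loops to $1$.
Conjugation gives a homomorphism $\kappa:\Delta\to\Gamma$ which extends the
inclusion of $\pi$.

Let $O'$ be a conjugate of $O$. Composing $\kappa$ with the action of $\Gamma$
we obtain $\theta_{O'}:\Delta\to\Sym(O')$. Its image is $\Alt(O')$, by
Lemma~\ref{conjugates} and because $\Gamma$ is perfect. It is the only
extension to $\Delta$ of the action of $\pi$ on $O'$, because $\Alt(O')$ has
trivial centralizer. Let $Z_{O'}\to\mathbb{P}^1$ be the corresponding
covering. By this uniqueness it is the only covering, unramified outside
$\mathcal{B}$ and with ramification indices dividing $r$, whose normalized
pullback to $X$ is $X_{O'}$. It follows from \S\ref{galois}(ii) that
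$(Z_O)^\sigma=Z_{\sigma O}$. So all the $Z_{O'}$ have the same ramification
indices over each $z_i$. They are pairwise non-isomorphic by
Lemma~\ref{conjugates}.

An orientation preserving homeomorphism of $(\mathbb{P}^1,\mathcal{B})$
induces an automorphism $\psi$ of $\Delta$ which preserves $\pi$. Let
$f\in\Gamma$ be the restriction of $\psi$ to $\pi$. Then
$\kappa(\psi(\delta))=f\kappa(\delta)f^{-1}$ for all $\delta\in\Delta$. Hence
$\theta_{O'}\circ\psi$ is conjugate to $\theta_{O'}$ by an element of
$\Alt(O')$. This has two consequences. First, the $r$ local monodromies are
conjugate in $\Alt(O')$, and they are nontrivial since they generate this
group. After a suitable numbering of the sheets they lie in one conjugacy
class of $A_n$, the same for all $O'$. Second, the isomorphism class of
$Z_{O'}$ is fixed by the braid group, so it lies on a component of degree one.
Distinct conjugates $O'$ thus give distinct components, and their number was
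estimated in the proof of Theorem~\ref{unbranched}.
\end{proof}

\end{document}
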